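\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\ucal}{\mathcal{U}}
\newcommand{\vcal}{\mathcal{V}}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{defn}[theo]{{\sc Definition}}

\title[Bergman kernels of generic smooth metrics]{Bergman kernels of generic smooth metrics decay exponentially along a subsequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bergman kernels of the powers $L^k$ of a positive line bundle are $O(e^{-ck})$ away from the diagonal when the metric is real analytic. For smooth metrics the general bound is of order $e^{-A\sqrt{k\log k}}$, and Zelditch asked which behavior is typical. We prove that on every polarized manifold the Bergman kernels of a Baire generic smooth metric decay exponentially along a subsequence of powers, at all positive distances simultaneously. Such a metric is not analytic, or even Gevrey, on any open set. The passage to a subsequence cannot be avoided. The proof rests on a local limit theorem which identifies long products of Toeplitz operators with the $L^2$ inner products of K\"ahler metrics.
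\end{abstract}

\maketitle

\section{Introduction}

Let $L\to M$ be an ample line bundle over a compact connected complex manifold of dimension $m\geq1$. Let $\hcal$ be the space of smooth Hermitian metrics on $L$ with positive curvature, in the $C^\infty$ topology. A metric $h\in\hcal$ and the volume form of its curvature define an inner product on $H^0(M,L^k)$, whose reproducing kernel is the Bergman kernel $\Pi_{h^k}(z,w)$. We fix a Riemannian distance $d$ and measure the kernel away from the diagonal by
\[
E_k(h,\delta)=\max_{d(z,w)\geq\delta}|\Pi_{h^k}(z,w)|_{h^k}.
\]
If $h$ is real analytic, then $E_k(h,\delta)=O(e^{-c(\delta)k})$; see \cite{HX18}. If $h$ is only smooth, Christ proved that $E_k(h,\delta)=O(e^{-A\sqrt{k\log k}})$ for every $A$ \cite{Ch13a}, and he showed by examples that this is optimal \cite{Ch03}.

Zelditch asked what rate is typical for smooth metrics, and whether properties of the metric can be read off from the rate \cite[\S1]{Ch13a}. Exponential decay was expected to be exceptional: he conjectured that it forces analyticity, even if it holds only for a sparse sequence of $k$ \cite{Ch13b}. The main result of this article is that exponential decay along a subsequence is in fact the generic behavior.

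\subsection{Exponential decay along a subsequence}
A subset of $\hcal$ is \emph{residual} if it contains a countable intersection of dense open sets. Residual sets are dense.

\begin{theo}\label{MAIN}
For every $(M,L)$, the metrics $h$ with the following property form a residual subset of $\hcal$. There are a sequence $k_n\to\infty$ and numbers $c(\delta)>0$ such that, for every $\delta>0$,
\begin{equation}\label{FAST}
E_{k_n}(h,\delta)\leq e^{-c(\delta)k_n}\qquad\text{for all large }n.
\end{equation}
\end{theo}

One sequence serves all $\delta$, so \eqref{FAST} says that the kernels $\Pi_{h^{k_n}}$ are exponentially localized on every scale and at every point.

For a coordinate ball $B$ and integers $C,s$, the metrics whose potential satisfies $\sup_B|\nabla^j\varphi|\leq C^{j+1}j!^s$ for all $j$ form a closed set with empty interior. Removing countably many such sets gives the following.

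\begin{cor}
There is a residual set of metrics which satisfy \eqref{FAST} and belong to no Gevrey class on any nonempty open subset of $M$. In particular they are nowhere analytic.
\end{cor}

\subsection{Necessity of the subsequence}
A much simpler argument shows that the same metrics are as badly behaved as Christ's bound allows along other powers.

\begin{prop}\label{SLOW}
Let $z\neq w$ and $\lambda_k\to\infty$. For a residual set of $h\in\hcal$,
$|\Pi_{h^k}(z,w)|_{h^k}>e^{-\lambda_k\sqrt{k\log k}}$ for infinitely many $k$.
\end{prop}

Together the two results answer the question in the sense of Baire category. The typical metric has no single rate of decay, and it reaches both extremes infinitely often.

\subsection{Local limit theorem}
Our local limit theorem resembles the central limit theorem of Zelditch and Zhou \cite{ZZ18}. On a toric manifold they regard the Bergman kernel at the pairs $(e^{-it/2}z,e^{it/2}z)$ as the characteristic function of a system of weights. Expanding its phase on the scale $k^{-1/2}$, they find that the weights obey the limit laws of a $k$-fold convolution power, although in general they are not one.

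Our theorem goes in the opposite direction. We begin with a true product $U_k$ of $O(k)$ Toeplitz operators, and regard the kernel of $U_k^*U_k$ at the pairs $(\exp_xu,\exp_x(-u))$ as a characteristic function. A Gaussian inversion integral then produces a positive weight whose $L^2$ norm is $\|U_ks\|$, up to an exponentially small error (Theorem \ref{LLT}).

The Bergman kernel of this weight is found by inverting the factors one at a time. We arrange that the inverse of each factor decays at a definite exponential rate across a set of walls which cut $M$ into small cells. Different factors have different walls, and no point lies on all of them. This leaves enough freedom to approximate every nearby smooth metric with no loss in the rate.

\subsection{Related results}
Christ \cite{Ch13b} proved that for weights on $\mathbb C^m$ depending only on $\re z$, exponential decay along a subsequence does imply analyticity. Theorem \ref{MAIN} shows that without symmetry no form of this implication survives, even on a small open set. Off-diagonal decay for smooth toric metrics is studied in \cite{Z16}. Hezari and Xu \cite{HX18} obtained intermediate rates, all subexponential, for Gevrey and quasi-analytic metrics. The exponential estimates of \cite{RSV,De,HX19} all start from analyticity on an open set. We know of no earlier example of \eqref{FAST} with a nowhere analytic metric.

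Several of our tools are standard. Contour deformations in exponentially weighted spaces follow Sj\"ostrand \cite{Sj}, and testing an operator at a point of maximum modulus is the Wiman--Valiron method. The dual potential in \S\ref{DUAL} is the complex Legendre transform of \cite{BCKR}. Lemma \ref{MOVE} adapts the $\dbar$ approximation of functions and isotopies on totally real submanifolds \cite{HW,FLO}, and Lemma \ref{EXTEND} is a fragmentation argument in the spirit of \cite{Ba}.

Our sequence $k_n$ depends on $h$, and we have no estimate for it or for $c(\delta)$. We do not know whether exponential decay for \emph{all} $k$ implies analyticity on some open set.

\section{Background on analytic metrics}

Real analytic metrics are dense in $\hcal$, for instance by approximation with Fubini--Study metrics \cite{Z98}. We fix one, $h_0=e^{-\varphi}$, and work near it. For $\psi\in C^\infty(M,\R)$ put $h_\psi=h_0e^{-\psi}$, $\omega_\psi=\frac i2\pa\dbar(\varphi+\psi)$ and $dV_\psi=\omega_\psi^m/m!$. Distances and exponential maps refer to $\omega_0$. For $s\in H^0(M,L^k)$ we write
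\[
|s|_\psi=|s|_{h_0^k}e^{-k\psi/2},\qquad \|s\|_\psi=\max_M|s|_\psi,\qquad \|s\|^2=\int_M|s|_0^2\,dV_0 .
\]
Constants $C,c$ never depend on $k$ or $s$.

\subsection{The Bergman kernel and the diastasis}
Let $\Phi(z,\bar w)$ be the holomorphic extension of $\varphi$ from the diagonal. Calabi's diastasis is
\[
D(z,w)=\varphi(z)+\varphi(w)-2\re\Phi(z,\bar w)=d(z,w)^2+O(d(z,w)^3).
\]
We use two known facts about $\Pi_k=\Pi_{h_0^k}$. On $M\times M$,
\begin{equation}\label{GAUSS}
|\Pi_k(z,w)|_0\leq Ck^me^{-ckd(z,w)^2}
\end{equation}
by \cite[Corollary 1.4]{HX18}. In particular $\|s\|_0^2\leq Ck^m\|s\|^2$. On a fixed neighborhood of the diagonal,
\begin{equation}\label{PARAM}
\Pi_k(z,w)=(k/\pi)^me^{k\Phi(z,\bar w)}a_k(z,\bar w)+R_k(z,w),\qquad |R_k|_0\leq Ce^{-ck},
\end{equation}
where $a_k$ is holomorphic and $a_k=1+O(1/k)$ uniformly \cite{RSV,De,HX19}.

\subsection{Symbols and Toeplitz operators}
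The function $D$ is strictly plurisubharmonic near the diagonal of $M\times\overline M$, so the tubes $Y_r=\{D<r^2\}$ are Stein for small $r$. The map $(z,w)\mapsto(z,\eta)$, $\eta=-\pa_zD(z,w)$, identifies $Y_r$ with a neighborhood of the zero section of $T^{*1,0}M\cong T^*M$. Holomorphic coordinates are $z$ and $\pa\varphi(z)+\eta=\pa_z\Phi(z,\bar w)$. Fix $r_0$ so small that all of this holds near $\overline{Y_{3r_0}}$ and that $|\eta|^2$ is strictly plurisubharmonic there. Put $Y=Y_{r_0}$.

A \emph{symbol} is a holomorphic function $P$ on $Y_{2r_0}$. Its Toeplitz operator on $H^0(M,L^k)$ is $T_Ps=\Pi_k(P|_{\eta=0}\,s)$. For any function on a tube let $P^*(z,w)=\overline{P(w,z)}$. Then $T_P^*=T_{P^*}$.

\begin{lem}\label{MEAN}
For every $A$ there is $\eps(A)>0$ with the following property. Let $P$ be a symbol, and suppose that
\begin{equation}\label{SMALL}
\|\theta\|_{C^2}\leq A,\qquad\|\theta\|_{C^1}\leq\eps(A)
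\end{equation}
and $\|s\|_\theta\leq1$. Let $z\in M$, and evaluate $P$ and $\pa_\eta P$ at $(z,\pa\theta(z))$.
\begin{enumerate}
\item[(a)] With $C=C(A,P)$, we have
$|T_Ps-Ps|_\theta(z)\leq C\sqrt{(1-|s|_\theta(z))/k}+C/k$.
\item[(b)] Suppose that on a ball of fixed radius about $z$ we have $\varphi+\theta=2\re\Psi$ with $\Psi$ holomorphic, and write $s=e^{k\Psi}b$. Then at $z$
\[
e^{-k\Psi}T_Ps=(P+O(k^{-1}))\,b+k^{-1}\pa_\eta P\cdot\pa b+O(k^{-3/2}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
In local coordinates put $\phi=\varphi+\theta$ and
$g(u)=s(z+u)e^{-k\phi(z)/2-ku\cdot\pa\phi(z)}$. Then $|g(0)|=|s|_\theta(z)$ and $|g(u)|\leq e^{kA'|u|^2/2}$, where $A'\geq1$ depends only on $A$.

Insert \eqref{PARAM} in the integral defining $T_Ps(z)$, and restrict to $y=z+u$ with $|u|\leq\rho$. Write $\Phi(z,v)-\Phi(y,v)=-u\cdot\vartheta$, where $\vartheta=\int_0^1\pa_1\Phi(z+tu,v)\,dt$, and use $\vartheta$ as a variable in place of $v=\bar y$. The integrand becomes $e^{-ku\cdot\vartheta}a(z,y,\vartheta)s(y)$. The amplitude $a$ is holomorphic and bounded, and $a(z,z,\pa\varphi(z)+\eta)=P(z,\eta)+O(1/k)$.

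Deform the contour linearly in $\vartheta$ to $\vartheta=\pa\phi(z)+A'\bar u$. It stays in the domain of $a$ if $\rho$ and $\eps(A)$ are small in terms of $A'$. The exponent $\frac12(\phi(y)-\phi(z))-\re u\cdot\vartheta$ is affine along the deformation. For $|u|=\rho$ it is at most $-c\rho^2+\eps(A)$ at the start and at most $-A'\rho^2/2$ at the end. If $\eps(A)$ is small compared with $\rho^2$, Stokes' theorem and \eqref{GAUSS} give
\[
e^{-k\phi(z)/2}T_Ps(z)=J(g)+O(e^{-ck}),
\]
where
\[
J(f)=\Big(\frac{kA'}\pi\Big)^m\int_{|u|\leq\rho}a(z,z+u,\pa\phi(z)+A'\bar u)f(u)e^{-kA'|u|^2}du .
\]
Expand $a$ to first order in $u,\bar u$ and use circular symmetry. If $f$ is holomorphic and $|f|\leq C|u|^le^{kA'|u|^2/2}$, with $l=0$ or $1$, we get
\begin{equation}\label{MOMENT}
J(f)=Pf(0)+k^{-1}\pa_\eta P\cdot\pa f(0)+O(k^{-1-l/2}).
\end{equation}

For (a), Cauchy's estimates give $|\pa^2g|\leq Ck$ on $|u|\leq k^{-1/2}$. Choosing the direction of $u$ suitably, we find $|g(0)|+t|\pa g(0)|\leq1+Ckt^2$ for $0<t\leq k^{-1/2}$. Hence $|\pa g(0)|\leq C\sqrt{k(1-|g(0)|)}$, and (a) follows from \eqref{MOMENT}.

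For (b), shrink the ball in $J(g)$ to the given one, at an exponentially small cost. Up to a unimodular constant $g(u)=g_0(u)b(z+u)$, where $g_0=e^{k(\Psi(z+u)-\Psi(z)-u\cdot\pa\Psi(z))}$ and $|b|\leq1$. Apply \eqref{MOMENT} to $g_0$ with $l=0$, and to $g_0(u)(b(z+u)-b(z))$ with $l=1$.
\end{proof}

The next estimates lose only a factor $1+C/k$, so they can be iterated $O(k)$ times.

\begin{lem}\label{STEP}
Let $P$ be a symbol, $N\geq1$ and $q=\frac1N\log|P|^2$. Let $\theta_t$ be a smooth family on a compact time interval satisfying \eqref{SMALL}, let $k$ be large, and put $t'=t+N/k$.
\begin{enumerate}
\item[(a)] If $\pa_t\theta\geq q(z,\pa\theta)$, then $\|T_Ps\|_{\theta_{t'}}\leq(1+C/k)\|s\|_{\theta_t}$.
\item[(b)] If $\pa_t\theta\geq-q(z,\pa\theta)$, then $T_P$ is invertible and $\|T_P^{-1}s\|_{\theta_{t'}}\leq(1+C/k)\|s\|_{\theta_t}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $R=e^{k(\theta_{t'}-\theta_t)/2}=e^{N\pa_t\theta/2}(1+O(1/k))$. It is bounded above and away from zero.

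(a) Let $\|s\|_{\theta_t}=1$ and $\lambda=|s|_{\theta_t}(z)$. Since $|P|\leq R+C/k$, Lemma \ref{MEAN}(a) gives $|T_Ps|_{\theta_t}(z)\leq R\lambda+C\sqrt{(1-\lambda)/k}+C/k\leq R+C'/k$. Divide by $R$.

(b) Let $\|s\|_{\theta_{t'}}=1$, with the maximum attained at $z$. Lemma \ref{MEAN}(a) gives $|T_Ps|_{\theta_{t'}}(z)\geq|P|-C/k\geq R^{-1}-C'/k$. So $\|T_Ps\|_{\theta_t}\geq1-C''/k$. In particular $T_P$ is injective, hence invertible.
\end{proof}

\subsection{Weights and metrics}

\begin{lem}\label{VOL}
Let $h_\psi\in\hcal$, and let $b_k>0$ with $\log b_k$ bounded in $C^\infty(M)$. For large $k$ there are $v_k=O(1/k)$ in $C^\infty(M)$ such that $e^{-kv_k}dV_{\psi+v_k}=b_k\,dV_0$.
\end{lem}

\begin{proof}
Write $b_kdV_0=e^{F_k}dV_\psi$ and $\log(dV_{\psi+v}/dV_\psi)=\Delta v+\mathcal R(v)$. Here $\Delta$ is the complex Laplacian of $\omega_\psi$, and $\mathcal R$ vanishes to second order in $\pa\dbar v$. The equation is $v=(k-\Delta)^{-1}(\mathcal R(v)-F_k)$. On Sobolev spaces, $(k-\Delta)^{-1}$ has norm $O(1/k)$ on $H^{l+2}$ and norm $O(1)$ from $H^l$ to $H^{l+2}$. For $l>m$ the right side is therefore a contraction of a ball of radius $C_l/k$ in $H^{l+2}$. The fixed points for different $l$ agree for large $k$ by uniqueness, and they are smooth by elliptic regularity.
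\end{proof}

\section{Products of Toeplitz operators: the local limit theorem}

A \emph{piece} is a triple $(N,P,Q)$, where $N$ is a positive integer, $P$ is a symbol, $Q\in C^\infty(\overline Y,\R)$, and
\[
q:=\tfrac1N\log|P|^2\leq Q\quad\text{on }Y .
\]
The piece $(1,1,0)$ is called \emph{idle}. A \emph{scheme} assigns a piece to each interval of a finite partition of $[0,1]$ with rational endpoints. We write $P_t,q_t,Q_t$ for the data at time $t$. Conditions imposed for all $t$ are understood to hold from both sides at an endpoint. The \emph{cost} of a scheme is $\int_0^1\|Q_t\|_{C^2}dt$.

If the cost is small, the Hamiltonian flow of $Q_t$ on $T^*M$ is $C^1$ close to the identity. The method of characteristics then solves
\begin{equation}\label{HJ}
\pa_t\psi_t+Q_t(z,\pa\psi_t)=0,\qquad\psi_0=0 .
\end{equation}
The projected characteristics define diffeomorphisms $\kappa_t$ of $M$, with $\kappa_0=\mathrm{id}$. We call $\psi_1$ the \emph{endpoint} of the scheme.

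\begin{defn}
A scheme is \emph{admissible} if
\begin{enumerate}
\item[(i)] its cost, the norms $\|\psi_t\|_{C^3}$, and the $C^2$ distances from $\kappa_t$ to the identity are less than $\eps_0$;
\item[(ii)] for each $t$, $Q_t=q_t$ on a neighborhood of the graph of $\pa\psi_t$.
\end{enumerate}
\end{defn}

The constant $\eps_0>0$ depends only on $h_0$, and will be subject to finitely many smallness conditions. We assume from the start that it makes $h_{\psi_t}$ positive and $\kappa_t^{\pm1}$ $2$-Lipschitz. The neighborhood in (ii) may be arbitrarily thin.

We let $k$ run through the large multiples of a suitable integer. Divide each interval carrying a piece $(N,P,Q)$ into steps of length $N/k$, and attach $T_P$ to each step. This gives times $0=t_0<\dots<t_n=1$, with $n=O(k)$, and operators $T_1,\dots,T_n$. Put
\[
U_k=T_1T_2\cdots T_n .
\]

\begin{theo}\label{LLT}
There is $c_1>0$, depending only on $h_0$, such that the following holds if $\eps_0$ is small. For every admissible scheme there are functions $b_k>0$, with $\log b_k$ bounded in $C^\infty(M)$, such that
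\[
\Big|\,\|U_ks\|^2-\int_M|s|^2_{\psi_1}b_k\,dV_0\Big|\leq Ce^{-c_1k}\|s\|^2,\qquad s\in H^0(M,L^k).
\]
\end{theo}

The constant $C$ depends on the scheme, but the rate $c_1$ does not. The proof occupies the rest of this section.

\subsection{The dual potential}\label{DUAL}
Put $\psi_t^*(x)=-\min_y\,[\psi_t(y)+D(x,y)]$, where $y$ ranges over a fixed small ball about $x$. Since $\psi_t$ is small in $C^2$, the minimum is unique and nondegenerate, and the map $x\mapsto y$ is a diffeomorphism $C^1$ close to the identity. The same pairs $(x,y)$ realize
\begin{equation}\label{LEG}
\psi_t(y)=-\min_x\,[\psi_t^*(x)+D(x,y)] .
\end{equation}
At such a pair, $\pa\psi_t(y)=-\pa_yD$ and $\pa\psi_t^*(x)=-\pa_xD$. Thus the interchange of the two factors of $Y$ takes the graph of $\pa\psi_t$ to the graph of $\pa\psi_t^*$. Also $\pa_t\psi^*_t(x)=-\pa_t\psi_t(y)$, so
\begin{equation}\label{HJDUAL}
\pa_t\psi_t^*=Q_t^*(x,\pa\psi_t^*)=q_t^*(x,\pa\psi_t^*).
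\end{equation}
By (ii), equation \eqref{HJ} is real analytic near its solution. Hence $\psi_t$ and $\psi_t^*$ are real analytic in $(t,x)$ on each closed interval of the partition. Let $\Psi_t(z,\bar w)$ be the holomorphic extension of $\varphi+\psi_t^*$.

\subsection{The kernel of $U_k^*U_k$}
Let $G_j(z,w)$ be the kernel of $(T_1\cdots T_j)^*(T_1\cdots T_j)$. It is a holomorphic section over $M\times\overline M$, and $G_0=\Pi_k$. If $T_{j+1}=T_P$, then $G_{j+1}$ is obtained from $G_j$ by applying $T_{P^*}$ in $z$ and its complex conjugate in $w$. This is a Toeplitz operator on the analytic polarized manifold $M\times\overline M$. On the graph of a real function $p(z,w)$, its symbol is $P^*(z,\pa_zp)\overline{P^*(w,\pa_wp)}$.

Fix a smooth nondecreasing $\chi$ with $\chi(x)\leq x$, equal to $x$ for $x\leq1$ and constant for $x\geq2$. Put $p_0=-r^2\chi(D/r^2)$, extended by a constant to $M\times M$. Then $\|p_0\|_{C^1}\leq Cr$ and $\|p_0\|_{C^2}\leq C$, uniformly in $r$. Fix $r$ small, depending only on $h_0$. Then $p_0$ satisfies \eqref{SMALL} on $M\times\overline M$ with strict inequalities, and $|G_0|_0^2\leq Ck^{2m}e^{kp_0}$ by \eqref{GAUSS} and \eqref{PARAM}.

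For $\eps_0$ small in terms of $r$, solve
\begin{equation}\label{HJ2}
\pa_tp_t=Q_t^*(z,\pa_zp_t)+Q_t^*(w,\pa_wp_t)
\end{equation}
by characteristics. The solution is symmetric in $(z,w)$, and
\begin{equation}\label{CLOSE}
\|p_t-p_0\|_{C^2}\leq C_r\eps_0,
\end{equation}
with $C_r$ independent of the scheme. Since $q_t\leq Q_t$, Lemma \ref{STEP}(a) applies at every step and gives
\begin{equation}\label{UPPER}
|G_j|_0^2\leq Ck^{2m}e^{kp_{t_j}}\quad\text{on }M\times M,\qquad 0\leq j\leq n .
\end{equation}

By analytic continuation of \eqref{HJDUAL} and by (ii), the function $2\re\Psi_t-\varphi(z)-\varphi(w)$ solves \eqref{HJ2} near the diagonal. Its initial value is $-D=p_0$, and by symmetry its characteristics preserve the diagonal. It therefore equals $p_t$ on a neighborhood of the diagonal. There we write
\[
G_j=k^me^{k\Psi_{t_j}}g_j .
\]
By \eqref{UPPER}, the holomorphic functions $g_j$ are bounded uniformly in $j$ and $k$, and so are their derivatives on a smaller neighborhood.

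On the diagonal $g_j$ is real, and $e^{k(\Psi_{t_{j+1}}-\Psi_{t_j})}=|P^*|^2(1+O(1/k))$ by \eqref{HJDUAL}. With $V=\pa_\eta P^*/P^*$, Lemma \ref{MEAN}(b) gives there
\[
g_{j+1}=(1+O(k^{-1}))g_j+k^{-1}(V\cdot\pa_z+\overline V\cdot\pa_{\bar w})g_j+O(k^{-3/2}).
\]
The vector field in this formula is real and tangent to the diagonal. So, up to $O(k^{-2})$, the sum $g_j+k^{-1}(V\cdot\pa_z+\overline V\cdot\pa_{\bar w})g_j$ is the value of $g_j$ at a nearby point of the diagonal. The minima over the diagonal therefore satisfy
\[
\min g_{j+1}\geq(1-C/k)\min g_j-Ck^{-3/2}.
\]
Since $g_0=\pi^{-m}+O(1/k)$ on the diagonal and $n=O(k)$, we obtain for large $k$
\begin{equation}\label{LOWER}
g_n(x,x)\geq c>0 .
\end{equation}

\subsection{Inversion: Proof of Theorem \ref{LLT}}
Let $\nu(z,\bar w)$ be the holomorphic $2m$-form extending $dV_0$. Near the diagonal of $M\times\overline M\times M\times\overline M$, with points $(z,w,y,y')$, consider the holomorphic form of top degree
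\[
\Omega=G_n(z,w)\,s(y)\overline{s(y')}\,e^{-k\Phi(y,\bar w)-k\Phi(z,\bar y')}\,\nu(y,\bar w)\wedge\nu(z,\bar y').
\]
It does not depend on the local frame. For $0\leq t\leq1$ let $\Gamma_t$ be the chain
\[
z=\exp_yu,\quad w=\exp_y((t-1)u),\quad y'=\exp_y(tu),\qquad u\in T_yM,\ |u|\leq r/3 .
\]
Put $c_1=r^2/30$. On $\Gamma_1$ we have $w=y$ and $y'=z$. So $\int_{\Gamma_1}\Omega$ is the part with $d(z,w)\leq r/3$ of the double integral for $\langle U_k^*U_ks,s\rangle$. On the remaining part $p_0\leq-r^2/10$, so that part is $O(e^{-c_1k})\|s\|^2$ by \eqref{CLOSE} and \eqref{UPPER}.

On $\Gamma_t$ we have $|\Omega|\leq Ck^{2m}e^{kH}\|s\|^2$, where
\[
H=\tfrac12\big[p_1(z,w)+D(y,w)+D(z,y')\big]\leq-(1-t^2/2)|u|^2+C|u|^3+C_r\eps_0 .
\]
Here we used $d(z,w)=(2-t)|u|$ and $d(y,w)=d(z,y')=(1-t)|u|$. For $|u|=r/3$ this is less than $-r^2/20$. By Stokes' theorem we may replace $\Gamma_1$ by $\Gamma_0$, with error $O(e^{-c_1k})\|s\|^2$.

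On $\Gamma_0$ we have $y'=y$. Let $\Sigma_x=\{(\exp_xu,\exp_x(-u)):|u|\leq r/3\}$. Integrating first in $u$, we get $\int_{\Gamma_0}\Omega=\int_M|s|_0^2f\,dV_0$ with
\begin{equation}\label{INV}
f(y)=\int_{\Sigma_y}G_n(z,w)\,e^{k(\varphi(y)-\Phi(y,\bar w)-\Phi(z,\bar y))}\,\nu_y .
\end{equation}
Here $\nu_y$ is a holomorphic $2m$-form in $(z,\bar w)$, smooth in $y$. On $\Sigma_y$ it equals Lebesgue measure $du$ at $u=0$.

Let $d(x,y)\leq C\eps_0$. On $\Sigma_x$ the integrand of \eqref{INV} is bounded by $Ck^me^{kH}$, with $H$ as above and $y'=y$. This exponent is even in $u$. By \eqref{CLOSE}, its Hessian is close to that of $-|u|^2$. Hence
\begin{equation}\label{TAIL}
H\leq\psi_1^*(x)+D(x,y)-|u|^2/2 .
\end{equation}
By Stokes' theorem again, we may replace $\Sigma_y$ in \eqref{INV} by $\Sigma_x$, where $x=x(y)$ is the minimum point in \eqref{LEG} for $t=1$. The error is $O(e^{-c_1k})$. Write the new integral as $e^{-k\psi_1(y)}\tilde b_k(y)$.

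By \eqref{TAIL} and \eqref{LEG}, the complement of any fixed neighborhood of $u=0$ makes an exponentially small contribution to $\tilde b_k$. The same holds for its derivatives in $y$, which cost only powers of $k$. Near $u=0$ the integrand is $k^mg_ne^{k\Xi}\nu_y$, where $\Xi$ is the holomorphic extension of $\psi_1^*+D(\cdot,y)$. This phase has a nondegenerate critical point at $(x,x)$, with critical value $-\psi_1(y)$. The Gaussian expansion on the scale $u=O(k^{-1/2})$ shows that $\tilde b_k$ is bounded in $C^\infty(M)$, and that
\[
\tilde b_k(y)=\gamma(y)g_n(x,x)+O(1/k).
\]
The factor $\gamma(y)$ is the Gaussian integral determined by the Hessian of $\Xi$ and by $\nu_y$. For small $\eps_0$ it is close to $\int e^{-|u|^2}du=\pi^m$. By \eqref{LOWER}, $b_k=\re\tilde b_k$ has the required properties. \qed

\medskip
We now apply Lemma \ref{VOL} with $\psi=\psi_1$. An admissible scheme thus determines metrics
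\begin{equation}\label{HK}
h_k=h_{\psi_1+v_k}\longrightarrow h_{\psi_1}\quad\text{in }\hcal,
\end{equation}
such that the inner product of $h_k$ on $H^0(M,L^k)$ is exactly $\int|s|^2_{\psi_1}b_k\,dV_0$.

\section{Barriers and exponential decay}

\begin{defn}
A \emph{barrier of width $\delta$} consists of numbers $\tau,K>0$ and finitely many functions $\beta_t(a)$ on $[0,1]\times M$ with values in $[0,1]$. They are smooth in $a$, and nondecreasing and piecewise constant in $t$, with finitely many rational jump times. For every $a\in M$, one of them satisfies
\begin{equation}\label{BETA}
\beta_0=1\ \text{outside }B(a,\delta),\qquad\beta_1(a)=0 .
\end{equation}
The \emph{wall} $W_t$ is the union of the sets $\supp d\beta_t$. An admissible scheme \emph{respects} the barrier if the sets
\[
Z_t=\{(z,\eta):z\in\kappa_t(W_t),\ |\eta-\pa\psi_t(z)|\leq\tau\}
\]
lie in $Y$, $P_t$ has no zero on $Z_t$, and $\int_0^1\max_{Z_t}|\nabla_\eta^2q_t|\,dt<K$.
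\end{defn}

\begin{prop}\label{DECAY}
For each barrier of width $\delta$ there is $c_*>0$ with the following property. For every admissible scheme which respects the barrier, the metrics \eqref{HK} satisfy $E_k(h_k,6\delta)<e^{-c_*k}$ for all large and sufficiently divisible $k$.
\end{prop}

\begin{proof}
Choose a step function $K_t\geq\max_{Z_t}|\nabla^2_\eta q_t|$ with rational jump times and $\int K_t\,dt<K$. Take $k$ so divisible that all jump times are among the $t_j$. Fix $a$, take $\beta$ as in \eqref{BETA}, and put $\tilde\beta_t=\beta_t\circ\kappa_t^{-1}$. By admissibility $\|\tilde\beta_t\|_{C^2}\leq C_0$, where $C_0$ depends only on the barrier. Set
\[
\theta_t=\psi_t+c\tilde\beta_t+C_0^2c^2\int_0^tK_{t'}\,dt' .
\]
Take $c>0$ so small that $cC_0\leq\tau$, that $cC_0^2K\leq\frac12$, and that $\theta_t$ satisfies \eqref{SMALL} with $A=1$. These conditions do not depend on the scheme.

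Between jumps, expand $\pa_t\theta+q_t(z,\pa\theta)$ about the graph of $\pa\psi_t$. The term of order zero vanishes by \eqref{HJ}. The term linear in $c$ vanishes because $\tilde\beta_t$ is constant along characteristics. The Taylor remainder is zero off $\kappa_t(W_t)$, and at most $C_0^2c^2K_t$ in absolute value on it. Thus $\pa_t\theta\geq-q_t(z,\pa\theta)$. At a jump $\theta_t$ can only increase. Iterating Lemma \ref{STEP}(b), we get
\[
\|U_k^{-1}s\|_{\theta_1}\leq C\|s\|_{\theta_0}.
\]
With $c=0$ this reads
\begin{equation}\label{BOUNDED}
\|U_k^{-1}s\|_{\psi_1}\leq C\|s\|_0 .
\end{equation}
If $\|s\|_0\leq1$ and $|s|_0^2\leq e^{-ck}$ on $B(a,\delta)$, then $\|s\|^2_{\theta_0}\leq e^{-ck}$ by \eqref{BETA}. For such $s$ we conclude that
\begin{equation}\label{LOCAL}
|U_k^{-1}s|^2_{\psi_1}(\kappa_1a)\leq Ce^{-ck/2}.
\end{equation}

The reproducing kernel $\Pi^U$ of the norm $\|U_ks\|$ is obtained from $\Pi_k$ by applying $U_k^{-1}$ in the first variable and its conjugate in the second. Let $d(a,a')\geq3\delta$. By \eqref{GAUSS}, after decreasing $c$ we have $|\Pi_k|_0^2\leq Ck^{2m}e^{-ck}$ on $B(a,\delta)\times B(a',\delta)$. Apply $U_k^{-1}$ in the first variable and evaluate at $\kappa_1a$. As a function of the second variable, the result has squared norm $O(k^{2m})$ everywhere by \eqref{BOUNDED}, and $O(k^{2m}e^{-ck/2})$ on $B(a',\delta)$ by \eqref{LOCAL}. A second use of \eqref{LOCAL}, with $c/2$ in place of $c$, gives
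\[
|\Pi^U(\kappa_1a,\kappa_1a')|_{\psi_1}^2\leq Ck^{2m}e^{-ck/4}.
\]
Since $\kappa_1$ is $2$-Lipschitz, this covers all pairs at distance at least $6\delta$.

Finally, \eqref{BOUNDED} bounds the $L^2$ operator norm of $(U_k^*U_k)^{-1}$ by $Ck^me^{\eps_0k}$. By Theorem \ref{LLT}, the Gram operator of $h_k$ is $U_k^*U_k+O(e^{-c_1k})$. If $\eps_0<c_1/10$, the resolvent identity gives $|\Pi_{h_k^k}-\Pi^U|_{\psi_1}\leq Ce^{-c_1k/2}$. The pointwise norms for $\psi_1$ and $\psi_1+v_k$ are uniformly equivalent. So $c_*=\min(c/9,c_1/3)$ works.
\end{proof}

\section{Construction of schemes: Proof of Theorem \ref{MAIN}}

\subsection{A single move}
We first add a smooth function $g$ to the potential, using symbols which are almost constant on a complex neighborhood of definite size away from $\supp g$.

\begin{lem}\label{MOVE}
There is $c_2>0$, depending only on $h_0$, with the following property. Let $\psi,g\in C^\infty(M,\R)$ satisfy $\|\psi+tg\|_{C^3}<\eps_0$ for $0\leq t\leq1$, and let $S=\supp g\neq\emptyset$. For each large $N$ there is a scheme for which the solution $\psi_t^N$ of the equation in \eqref{HJ}, with initial value $\psi$, exists and has the following properties.
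\begin{enumerate}
\item[(a)] The cost is at most $C\|g\|_{C^4}$, where $C$ depends only on bounds for $\psi$ and $g$ in $C^6$. Also $Q_t=q_t$ near the graph of $\pa\psi_t^N$.
\item[(b)] As $N\to\infty$, $\psi_t^N\to\psi+tg$ in $C^\infty(M)$, uniformly in $t$. The characteristic flows converge in the same sense to the flow $\dot z_i=-\frac12X_ig$. Here $X_i=\sum_j\phi^{i\bar j}\pa_{\bar z_j}$ and $\phi=\varphi+\psi+tg$.
\item[(c)] As $N\to\infty$, $P_t\to1$ uniformly in $t$ and on the set
\[
\{(z,\eta):z\notin S,\ |\eta-\pa\psi(z)|\leq c_2d(z,S)\}\subset Y .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $\eta'=\eta-\pa(\psi+tg)(z)$. The graph $\{\eta'=0\}$ is totally real, and
$-\frac12\sum_\alpha(X^\alpha g)(z)\,\eta'^\alpha/\alpha!$
is the formal holomorphic extension of $-g/2$ from it. Apply a partition of unity to $g$, and sum the terms with $|\alpha|\geq3$ by Borel's method. We obtain functions $\tilde g_t$ on $\overline{Y_{3r_0}}$, smooth in $t$ and supported over $S$. They satisfy $\tilde g_t=-g/2$ on the graph, $\dbar\tilde g_t=O(|\eta'|^\infty)$, and $\|\tilde g_t\|_{C^2}\leq C\|g\|_{C^4}$.

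The function $d(\cdot,S)^2$ is semiconcave with a constant independent of $S$. For small $c_2$ and $\eps_0$, the function
\[
\varrho=|\eta'|^2-c_2^2\,d(z,S)^2
\]
is therefore uniformly strictly plurisubharmonic on $Y_{3r_0}$, and the set in (c) lies in $Y$. The weight $\Theta=2\re\tilde g_t+\sigma\varrho$ is uniformly strictly plurisubharmonic if $\sigma=C\|g\|_{C^4}$ with $C$ large. For large $N$, H\"ormander's estimate on the Stein manifold $Y_{3r_0}$ \cite[Chapter VIII]{Dem} gives a solution of $\dbar u=\dbar e^{N\tilde g_t}$ with
\[
\int|u|^2e^{-N\Theta}\leq CN^2\int_{\{z\in S\}}|\dbar\tilde g_t|^2e^{-N\sigma|\eta'|^2}=O(N^{-\infty}).
\]
All derivatives of $\dbar u$ are $O(N^{-\infty})e^{N\Theta/2}$, and $\Theta$ is Lipschitz. Interior estimates on balls of radius $1/N$ then give
\begin{equation}\label{DBAR}
|\nabla^lu|\leq O(N^{-\infty})e^{N\Theta/2}\quad\text{on }Y_{2r_0}
\end{equation}
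for each $l$, uniformly in $t$. Put $P=e^{N\tilde g_t}-u$. On the set in (c) we have $\tilde g_t=0$ and $\varrho\leq0$, so (c) holds.

Let $\chi_N=\chi_0(N|\eta'|^2)$, where $\chi_0$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
Q=\chi_Nq+(1-\chi_N)(2\re\tilde g_t+\sigma|\eta'|^2).
\]
Where $N|\eta'|^2\geq1$, \eqref{DBAR} gives $|Pe^{-N\tilde g_t}|\leq1+o(1)e^{N\sigma|\eta'|^2/2}\leq e^{N\sigma|\eta'|^2/2}$. Thus $q\leq Q$. On $\supp\chi_N$, \eqref{DBAR} gives $q=2\re\tilde g_t+O(N^{-\infty})$ with all derivatives. Hence
\[
Q=\widehat Q+\sigma(1-\chi_N)|\eta'|^2,\qquad\widehat Q=2\re\tilde g_t+O(N^{-\infty})\ \text{in }C^\infty(\overline Y).
\]
The function $(1-\chi_N)|\eta'|^2$ is bounded in $C^2$ uniformly in $N$, so $\|Q\|_{C^2}\leq C\|g\|_{C^4}$ for large $N$.

On $[j/N,(j+1)/N]$ use the piece $(N,P,Q)$ constructed at $t=j/N$. Then $\widehat Q_t=2\re\tilde g_t+O(1/N)$ in $C^\infty(\overline Y)$. The function $\psi+tg$ solves the Hamilton--Jacobi equation for $2\re\tilde g_t$, with characteristics $\dot z_i=-\frac12X_ig$. The solution for $\widehat Q_t$ and its characteristics differ from these by $O(1/N)$ in $C^\infty$. On the graph of that solution $N|\eta'|^2=O(1/N)$, so $Q_t=\widehat Q_t=q_t$ nearby. It is therefore also the solution for $Q_t$. This proves (a) and (b).
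\end{proof}

Replacing each piece by $(N,P^n,nQ)$ compresses the move into a time interval of length $1/n$, without changing its cost or the conclusions.

\subsection{Gates}
A \emph{system of gates} for a scheme is a finite family $(I_l,O_l)$. The $I_l\subset(0,1)$ are disjoint closed rational intervals of positive length, in increasing order, on which the scheme is idle. The $O_l$ are open sets which cover $M$. An admissible scheme with gates is \emph{compatible} with a barrier if it respects the barrier and
\begin{equation}\label{CLEAR}
c_2\,d(W_t,O_l)>4\tau\qquad\text{for all $l$ and all }t\in I_l .
\end{equation}

\begin{lem}\label{ADD}
Let an admissible scheme with gates be compatible with finitely many barriers, and let $\delta>0$. After a change of gates, it is compatible with these barriers and with a further barrier of width $\delta$.
\end{lem}

\begin{proof}
Let $n$ be $2m+1$ times the number of gates, and put $\eps=\delta/(3n+2)$. Using a fine triangulation, cover $M$ by open sets $F_0,\dots,F_{2m}$, each a finite union of cells of diameter less than $\eps$ with disjoint closures. Replace each gate $(I,O)$ by $2m+1$ gates, with disjoint subintervals of $I$ and with the sets $O\cap F_j$. This preserves \eqref{CLEAR} for the old barriers. Number the new gates $(I_l,O_l)$, $1\leq l\leq n$, so that $O_l\subset F_{j(l)}$.

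Put $\rho_l=\eps+3\eps(n-l)$. For each point $x$ of a finite $\eps$-net, choose a smooth $\beta^l:M\to[0,1]$ which is $0$ on $B(x,\rho_l)$, is $1$ outside $B(x,\rho_l+3\eps)$, and is locally constant near $\overline{F_{j(l)}}$. This is possible because no closed cell meets both the closure of the first set and the complement of the second ball. Then $\beta^1\leq\dots\leq\beta^n$. Split $[0,1]$ into $n$ rational intervals, the $l$-th containing $I_l$ in its interior, and set $\beta_t=\beta^l$ on it. Then \eqref{BETA} holds for every $a\in B(x,\eps)$.

For $t\in I_l$, the wall $W_t$ is disjoint from $\overline{O_l}$. Also $P_t$ has no zero near the graph of $\pa\psi_t$. It remains to choose $\tau$ small and then $K$ large.
\end{proof}

\begin{lem}\label{EXTEND}
Let an admissible scheme with gates be compatible with finitely many barriers. Its endpoint $\psi_1$ has an open neighborhood $\ucal\subset C^\infty(M,\R)$ with the following property: every $\psi'\in\ucal$ is a $C^\infty$ limit of endpoints of admissible schemes with gates which are compatible with the same barriers.
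\end{lem}

\begin{proof}
Let $\chi_1,\dots,\chi_n$ be a partition of unity with $\supp\chi_l\subset\kappa_1(O_l)$. For $\psi'$ near $\psi_1$ and $0\leq l\leq n$, let $\psi_t^{(l)}$ be the backward solution of the equation in \eqref{HJ} with final value
\[
\psi_1+(\chi_1+\dots+\chi_l)(\psi'-\psi_1).
\]
These solutions are constant in $t$ on the gates. Put $g_l=\psi_t^{(l)}-\psi_t^{(l-1)}$ for $t\in I_l$. The two solutions agree along the characteristics which end outside $\supp\chi_l$. Hence, for $\psi'$ near $\psi_1$,
\begin{equation}\label{SUPP}
\supp g_l\subset\kappa_t(O_l),\qquad t\in I_l .
\end{equation}
Moreover $g_l\to0$ and $\psi_t^{(l)}\to\psi_t$ in $C^\infty$ as $\psi'\to\psi_1$.

Consider the path which follows the old equation, except that it adds $g_l$ linearly during a proper initial part of $I_l$, of length the reciprocal of an integer. It runs from $0$ to $\psi'$. Replace the additions with $g_l\neq0$, in order, by the moves of Lemma \ref{MOVE}, each started from the potential actually reached. Keep a closed subinterval of the rest of $I_l$, together with $O_l$, as a new gate. Taking the parameters $N$ large makes the new solution as close to this path as we wish. In particular its endpoint approximates $\psi'$.

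If $\ucal$ is small and the $N$ are large, the new potentials and flows are as close to $\psi_t$ and $\kappa_t$ as we wish, and the added cost is as small as we wish. The strict inequalities in (i) persist. Condition (ii) persists on the old pieces because it holds on a neighborhood of the old graphs, and it holds on the new pieces by Lemma \ref{MOVE}(a). So the new scheme is admissible.

Fix one of the barriers. On the old pieces the compact sets $Z_t$ move only slightly. So $P_t$ still has no zero on them, and $\int\max_{Z_t}|\nabla^2_\eta q_t|\,dt$ changes only slightly. On the new pieces in $I_l$, \eqref{CLEAR} and \eqref{SUPP} show that the base points of $Z_t$ satisfy $c_2d(z,\supp g_l)>2\tau$. By Lemma \ref{MOVE}(c), $P_t\to1$ on the fiber balls of radius $2\tau$ over these points. Since $P_t$ is holomorphic in $\eta$, Cauchy's estimates give $\nabla_\eta^2q_t\to0$ on $Z_t$. The total integral thus stays below $K$. Finally, \eqref{CLEAR} holds for the new gates because they are contained in the old ones.
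\end{proof}

\subsection{Completion of the proof of Theorem \ref{MAIN}}
Identify $\psi$ with $h_\psi$. Start from the idle scheme, with the single gate $([\frac13,\frac23],M)$ and no barriers. Let $\ucal_0\subset\hcal$ be a neighborhood of $h_0$ given by Lemma \ref{EXTEND}.

In the Banach--Mazur game on $\ucal_0$, two players alternately choose nonempty open sets $\vcal_1\supset\vcal_1'\supset\vcal_2\supset\vcal_2'\supset\cdots$. A set is residual if the second player has a strategy which forces $\bigcap\vcal_n'$ to lie in it \cite[Theorem 8.33]{Ke}. We describe such a strategy.

Before move $n$, the second player holds barriers of widths $1/(6j)$ for $j<n$, a compatible scheme with gates, and its neighborhood $\ucal_{n-1}\supset\vcal_n$ from Lemma \ref{EXTEND}. By that lemma there is a compatible scheme with endpoint in $\vcal_n$. Add a barrier of width $1/(6n)$ by Lemma \ref{ADD}. Let $c_*^{(n)}$ be its constant in Proposition \ref{DECAY}, and let $\ucal_n$ be the new neighborhood from Lemma \ref{EXTEND}.

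By \eqref{HK} and Proposition \ref{DECAY}, there is $k_n\geq n$ for which the set
\[
\vcal_n'=\big\{h\in\vcal_n\cap\ucal_n:\ E_{k_n}(h,1/j)<e^{-c_*^{(j)}k_n}\text{ for }1\leq j\leq n\big\}
\]
is nonempty. It is open, since $\Pi_{h^k}$ is continuous in $h$ for fixed $k$. The second player chooses $\vcal_n'$. A barrier is never changed once it has been chosen, so $c_*^{(j)}$ does not depend on $n$. Every $h\in\bigcap\vcal_n'$ therefore satisfies \eqref{FAST}.

Thus \eqref{FAST} holds on a residual subset of a neighborhood of each analytic metric. The union of these neighborhoods is open and dense in $\hcal$, and countably many of them cover it. This proves Theorem \ref{MAIN}. \qed

\section{Point masses: Proof of Proposition \ref{SLOW}}

We may assume that $\lambda_k\leq\log k$. For each $k_0$, the set of $h$ which satisfy the inequality for some $k\geq k_0$ is open. It suffices to show that its closure contains every analytic $h_0$.

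Join $z=x_0$ to $w=x_n$ by points with $d(x_j,x_{j+1})\leq\sqrt{\log k/k}$, where $n\leq C\sqrt{k/\log k}$. Put $\epsilon=k^{-\sqrt{\lambda_k}}$. For a set $J$ of indices, let $\Pi^J$ be the reproducing kernel for $h_0^k$ and the measure $dV_0+\epsilon\sum_{j\in J}\delta_{x_j}$. Uniformly in $J$ we have $\Pi^J=\Pi_k+O(k^{-\infty})$. By \eqref{PARAM}, $|\Pi^J(x_j,x_{j+1})|_0\geq1$ for large $k$. For $j\notin J$, the rank one perturbation formula reads
\[
\Pi^{J\cup\{j\}}(z,x_{j+1})=\Pi^J(z,x_{j+1})-\frac{\epsilon\,\Pi^J(z,x_j)\,\Pi^J(x_j,x_{j+1})}{1+\epsilon\,|\Pi^J(x_j,x_j)|_0}.
\]
So one of the two kernels has norm at least $\frac\epsilon4|\Pi^J(z,x_j)|_0$ at $(z,x_{j+1})$. Making the better choice for $j=1,\dots,n-1$ in turn, we find $J$ with
\begin{equation}\label{CHAIN}
|\Pi^J(z,w)|_0\geq(\epsilon/4)^n\geq e^{-C\sqrt{\lambda_k}\sqrt{k\log k}} .
\end{equation}

It remains to smooth the point masses. In real analytic coordinates $y\in\R^{2m}$ centered at $x_j$, the function $|s|_0^2$ extends holomorphically to a fixed polydisc, where it is bounded by $e^{Ck}\|s\|^2$. Replace $\delta_{x_j}$ by
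\[
\chi(y)\prod_{i=1}^{2m}\frac{\sin(k^2y_i)}{\pi y_i}e^{-k^2y_i^2}\,dy,
\]
where $\chi$ is a fixed cutoff equal to $1$ near $0$. In each variable, write the sine as a sum of two exponentials and shift the contours up and down. The residues give $|s|_0^2(x_j)$, and the error is $O(e^{-ck^2})\|s\|^2$. So \eqref{CHAIN} survives, up to a factor $\frac12$.

The new measure is $b_k\,dV_0$, with $b_k=1+O(k^{-\infty})$ in $C^\infty(M)$. By Lemma \ref{VOL}, its inner product is that of a metric $h_{v_k}$ with $v_k=O(1/k)$. These metrics tend to $h_0$, and they satisfy the required inequality for large $k$. \qed

\end{document}
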